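# The magnetic Weyl law for the Pauli operator in arbitrarily strong fields of variable direction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the semiclassical magnetic Weyl law for the counting function and all Riesz means of the three-dimensional Pauli operator, uniformly in the field strength $\mu\ge0$. The field may have any direction and any zero set. Locally, it need only be continuous, and Lipschitz near its zeros. If it is only $\alpha$-Hölder near its zeros, the law holds for $\mu^{1-\alpha}\hbar^{1+2\alpha}=O(1)$, and these exponents are optimal. We also prove Lieb–Thirring and Cwikel–Lieb–Rozenblum (CLR) bounds that grow linearly with the strength of a Lipschitz field.

## 1. Introduction

### Setting

Throughout, $A$ and $B=\operatorname{curl}A$ are continuous on $\mathbb R^3$. Every continuous divergence-free $B$ has such a potential, the Poincaré gauge centred at $x_0$:
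$$A(x)=\int_0^1 sB(x_0+s(x-x_0))\times(x-x_0)\,ds .$$
Two continuous potentials for $B$ differ by the gradient of a $C^1$ function. We study
$$P_W=[\sigma\cdot(-i\hbar\nabla-\mu A)]^2+W$$
on an open set $\Omega\subset\mathbb R^3$, with Dirichlet conditions.

For a quadratic form $H$, let $N(H;\Omega)$ be the maximal dimension of a space of Lipschitz spinors, compactly supported in $\Omega$, on which $H$ is negative definite. Put
$$M_0=N,\qquad M_\gamma(H;\Omega)=\gamma\int_0^\infty E^{\gamma-1}N(H+E;\Omega)\,dE\quad(\gamma>0).$$
By the variational principle, these are the counting function and the Riesz means of the negative eigenvalues.

For $b>0$ and $E\ge0$ let
$$p_0(b,E)=\frac b{2\pi^2}\Big(E^{1/2}+2\sum_{k\ge1}(E-2kb)_+^{1/2}\Big),\qquad p_\gamma(b,E)=\gamma\int_0^Eu^{\gamma-1}p_0(b,E-u)\,du,$$
and set $p_0(0,E)=E^{3/2}/(3\pi^2)$. Comparison of the sum with an integral shows that $p_0$ is continuous and
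$$0\le p_0(b,E)-\frac{bE^{1/2}}{2\pi^2}\le \frac{E^{3/2}}{3\pi^2}.\tag{1}$$
The *magnetic Weyl law* states that
$$\Delta(\hbar,\mu):=\frac1{1+\mu\hbar}\Big|\hbar^3M_\gamma(P_W;\Omega)-\int_\Omega p_\gamma(\mu\hbar|B|,W_-)\,dx\Big|\longrightarrow0\qquad(\hbar\to0).$$
If $0<\int|B|W_-^{\gamma+1/2}<\infty$ and $W_-\in L^{\gamma+3/2}$, this says that the ratio of the two terms tends to $1$.

### Known results

- Lieb, Solovej and Yngvason [LSY] proved the law for constant fields and $\gamma=1$, uniformly in $\mu$.
- For continuous fields of variable direction, Sobolev [So] proved it for $\gamma\ge1$ and $\mu\hbar=O(1)$. Balinsky, Evans and Lewis [BEL, Theorem 1] extended this to all $\gamma\ge0$. Both papers obtain uniformity in $\mu$ only for fields of constant direction.
- For $\gamma=1$ and more regular fields, Erdős and Solovej [ES1] reached $\mu\hbar^3\to0$. In [ES2, ES3] they proved Lieb–Thirring inequalities for $\gamma=1$ that are linear in the field strength, using four or five derivatives of the field or its direction. In [ES2] they also announced the uniform law for $\gamma=1$ and $B\in C^4$. To my knowledge its proof has not appeared.
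- Ivrii [Iv] obtained local asymptotics with remainder estimates, also for $\mu\hbar\ge1$. These concern sufficiently smooth data and fields that do not vanish or vanish nondegenerately. Savale [Sa] proved related sharp bounds for smooth contact potentials.

### New results

Write $\langle x\rangle=1+|x|$ and $q=\gamma+\frac32$.

**Theorem 1.** *Let $\gamma\ge0$ and $0\le\alpha\le1$. Let $B$ be continuous, and locally $\alpha$-Hölder in a neighbourhood of $Z=\{B=0\}$. (The latter is no condition if $\alpha=0$ or $Z=\emptyset$.) Let $W\in L^q_{\rm loc}(\Omega)$ and $W_-\in L^q(\Omega)$. Assume one of the following conditions at infinity.*

*(a) $\Omega$ is bounded or, more generally, $W\ge c>0$ outside some ball.*

*(b) For some $\nu>3/q$, all large $|x|$, and $|y-x|\le\langle x\rangle/2$,*
$$|B(x)|\le C\langle x\rangle^{-\nu},\qquad |B(x)-B(y)|\le C\langle x\rangle^{-\nu-\alpha}|x-y|^\alpha .$$

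*(c) $\gamma\ge1$, $W_-\in L^\gamma(\Omega)$, and $B$ is bounded and uniformly $\alpha$-Hölder on $\mathbb R^3$.*

*(d) $\alpha=0$ and $B\in L^q(\Omega)$.*

*Then, for every $K>0$, $\Delta(\hbar,\mu)\to0$ as $\hbar\to0$, uniformly over all $\mu\ge0$ with*
$$\mu^{1-\alpha}\hbar^{1+2\alpha}\le K.\tag{2}$$
*In particular, for $\alpha=1$ the convergence is uniform in all $\mu\ge0$.*

Case (d) recovers [BEL, Theorem 1] for fields continuous on $\mathbb R^3$. With $\alpha=1$, the theorem goes beyond the announcement of [ES2] in both the exponent $\gamma$ and the regularity of $B$. For example, the law for the counting function is uniform in $\mu$ in the following two cases:

- on bounded domains, for every continuous nonvanishing field;
- on $\mathbb R^3$, for every compactly supported Lipschitz field and every $W\in L^{3/2}$.

The range (2) is optimal for $\alpha=0$. For $0<\alpha<1$ it is optimal up to a power of $|\log\hbar|$.

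**Theorem 2.** *There is an absolute constant $c_0$ with the following property. Let $0\le\alpha<1$, $\hbar_n\to0$ and $K_n:=\mu_n^{1-\alpha}\hbar_n^{1+2\alpha}\to\infty$. If $\alpha>0$, assume also that $K_n\ge|\log\hbar_n|^{c_0}$. Then there is a continuous, $\alpha$-Hölder, compactly supported field such that, for $\Omega=(0,1)^3$, $W=-2$ and every $\gamma\ge0$,*
$$\limsup_n\Delta(\hbar_n,\mu_n)=\infty .$$

The proof of Theorem 1 rests on bounds that involve no derivatives of $B$. Let $D=D_A=\sigma\cdot(-i\nabla-A)$, self-adjoint in $L^2(\mathbb R^3;\mathbb C^2)$. Let $e(\lambda,x)=\sum_k|\varphi_k(x)|^2$, where $(\varphi_k)$ is an orthonormal basis of the range of $1(|D|\le\lambda)$.

Call an open ball $\mathbb B=\mathbb B(x,r)$ *good* if
$$\operatorname{osc}_{\mathbb B}B:=\sup_{y,z\in\mathbb B}|B(y)-B(z)|\le\tfrac18\inf_{\mathbb B}|B|+r^{-2}.$$
Every sub-ball of a good ball is good.

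**Theorem 3.** *Let $L:\mathbb R^3\to(0,\infty)$ be measurable, with $\mathbb B(x,L(x))$ good for all $x$. Let $0\le V\in L^q(\mathbb R^3)$. The constants below depend only on $\gamma$.*

*(i) $e(\lambda,x)\le C\big(\lambda^3+\lambda|B(x)|+|B(x)|/L(x)+L(x)^{-3}\big)$.*

*(ii) For $\gamma\ge1$,*
$$M_\gamma(D^2-V;\mathbb R^3)\le C\int\Big(V^q+|B|V^{q-1}+(|B|/L+L^{-3})V^\gamma\Big).$$

*(iii) Suppose that $L$ is $1$-Lipschitz. Put $B^*(x)=\sup_{\mathbb B(x,L(x))}|B|$ and $\Omega^*=\bigcup_{x\in\Omega}\mathbb B(x,L(x))$. Let $\mathcal V^{3/2}$ be the Hardy–Littlewood maximal function of $V^{3/2}$. Then*
$$N(D^2-V;\Omega)\le C\int_{\Omega^*}\big(V^{3/2}+B^*\mathcal V^{1/2}+B^*/L\big),$$
*and, for $0<\gamma<1$,*
$$M_\gamma(D^2-V;\Omega)\le C\int_{\Omega^*}\Big(\mathcal V^q+B^*\mathcal V^{q-1}+(B^*/L+L^{-3})\mathcal V^\gamma\Big).$$

Taking $L=L_c/16$, with $L_c$ the combined length scale of [ES2], recovers the main inequality of that paper. If $B$ has Lipschitz constant $h>0$, one may take $L=\max\{|B|/(17h),(2h)^{-1/3}\}$. Then $|B|/L+L^{-3}\le19h$.

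### Method and tools

Where $B$ is nearly constant, low-energy states have spin nearly parallel to $B$. Since spin is the velocity operator of $D$, all these states move in one direction. We use this in a positive commutator argument of Putnam–Kato type and in a spectral flow argument. The second is the mechanism of the chiral anomaly [NN]. Its use for bounding eigenvalues goes back to Vafa and Witten [VW].

We use two known results. The first is the magnetic CLR and Lieb–Thirring bound [AHS]:
$$M_\gamma((-i\nabla-A)^2-U;\mathbb R^3)\le C\int U_+^{q}\qquad(\gamma\ge0).\tag{3}$$
The second is the density of states for a constant field of strength $b\ge0$ [CdV]. If $C_s$ is a cube of side $s$ with an edge parallel to the field, then
$$\lim_{s\to\infty}s^{-3}N(D^2-E;C_s)=p_0(b,E).\tag{4}$$

From $D(fu)=fDu-i(\sigma\cdot\nabla f)u$ one gets the IMS formula. For a locally finite, locally Lipschitz partition of unity $\sum\chi_j^2=1$,
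$$\|Du\|^2=\sum_j\|D(\chi_ju)\|^2-\int I|u|^2,\qquad I=\sum_j|\nabla\chi_j|^2 .$$
If $H[u]\ge\sum_jH_j[\chi_ju]$, then $N(H)\le\sum_jN(H_j)$. Similarly, for $0<\eta<1$,
$$H\ge(1-\eta)H'+\eta H''\quad\Longrightarrow\quad M_\gamma(H)\le M_\gamma(H')+M_\gamma(H'').\tag{5}$$
Rotations of coordinates are always accompanied by the corresponding constant rotation of spinors.

## 2. A pointwise estimate

**Lemma 4.** *Let $u\in H^1$ have compact support, and suppose $|B-b\mathbf e_3|\le\varepsilon b$ on that support, with $b>0$. Then*
$$\langle u,\sigma_3u\rangle\ge(1-2\varepsilon)\|u\|^2-b^{-1}\|Du\|^2 .$$

*Proof.* The identity $\|Du\|^2=\|(-i\nabla-A)u\|^2-\langle u,\sigma\cdot B\,u\rangle$ extends to our potentials by mollification. Applied to a spinor $(f,0)$, it gives $\|(-i\nabla-A)f\|^2\ge\int B_3|f|^2$. Using this for both components of $u$, we get
$$\|Du\|^2\ge\langle u,(B_3-\sigma\cdot B)u\rangle\ge b\langle u,(1-\sigma_3-2\varepsilon)u\rangle.\qquad\square$$

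**Lemma 5.** *Let $\mathbb B=\mathbb B(x,r)$ be good, let $\Lambda\ge1/r$, and let $\psi,D\psi,D^2\psi\in L^2(\mathbb B)$. Then $\psi$ is continuous and*
$$|\psi(x)|^2\le C\Lambda(\Lambda^2+|B(x)|)\,S,\qquad S:=\sum_{j=0}^2\Lambda^{-2j}\|D^j\psi\|_{L^2(\mathbb B)}^2 .$$

*Proof.* First, if $\ell\le r$ and $|B|\le10\ell^{-2}$ on $\mathbb B(x,\ell)$, then
$$|\psi(x)|^2\le C\ell^{-3}\sum_{j=0}^2\ell^{2j}\|D^j\psi\|^2_{L^2(\mathbb B(x,\ell))}.\tag{6}$$
To see this, scale to $\ell=1$ and use the Poincaré gauge at $x$, so that $|A|\le5$. For $u$ supported in the unit ball,
$$\|u\|_6\le C\|\sigma\cdot\nabla u\|_2,\qquad\|u\|_\infty\le C\|\sigma\cdot\nabla u\|_6 .$$
The first is Sobolev's inequality. The second holds, with $u$ continuous, because the fundamental solution of $\sigma\cdot\nabla$ is $O(|y|^{-2})$ and so lies in $L^{6/5}_{\rm loc}$. Apply the first to cutoffs of $\psi$ and $D\psi$, and then the second to a cutoff of $\psi$. This proves (6).

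Let $b=|B(x)|$. If $b\le8\Lambda^2$, then (6) with $\ell=1/\Lambda$ proves the lemma.

Suppose $b>8\Lambda^2$. Rotate so that $B(x)=b\mathbf e_3$. Then $|B-b\mathbf e_3|\le b/4$ on $\mathbb B$, and $\ell:=b^{-1/2}<r/2$. Let $u=\chi\psi$, where $\chi\in C_c^\infty(\mathbb B)$ is a standard cutoff equal to $1$ on $\mathbb B(x,r/2)$. Then $\|u\|^2\le S$ and $\|Du\|^2\le C\Lambda^2S$.

Put $w(y)=e^{-|y_3-x_3|/(4\ell)}$. Since $\|D(wu)\|^2\le2\|Du\|^2+\frac b8\|wu\|^2$, Lemma 4 gives
$$\tfrac38\|wu\|^2\le\langle wu,\sigma_3wu\rangle+2\ell^2\|Du\|^2 .$$
Let $F(y_3)$ be the primitive of $w^2$ that vanishes at $x_3$, so that $|F|\le2\ell$. We have $D(Fu)=FDu-i\sigma_3w^2u$, and $D$ is symmetric. Hence
$$\langle wu,\sigma_3wu\rangle\le2|\langle Fu,Du\rangle|\le4\ell\|u\|\,\|Du\| .$$
Since $\ell\Lambda\le1$, it follows that $\|\psi\|^2_{L^2(\mathbb B(x,\ell))}\le C\|wu\|^2\le C\ell\Lambda S$. Now (6) gives
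$$|\psi(x)|^2\le C\ell^{-3}\big(\ell\Lambda+(\ell\Lambda)^2+(\ell\Lambda)^4\big)S\le Cb\Lambda S.\qquad\square$$

## 3. Proof of Theorem 3

**Part (i).** Take $\Lambda=\lambda+1/L(x)$. On the range of $1(|D|\le\lambda)$ we have $S\le3\|\psi\|^2$. Lemma 5 therefore bounds the norms of the two components of the functional $\psi\mapsto\psi(x)$. The sum of their squared norms is $e(\lambda,x)$.

**Part (ii).** Here and in Lemma 6 we use Rumin's method [Ru, Fr]. Let $(\psi_j)$ be a finite orthonormal family of test spinors, and let $\rho=\sum|\psi_j|^2$. By Bessel's inequality and $|z-z'|^2\ge\frac12|z|^2-|z'|^2$,
$$\sum_j\|D\psi_j\|^2=\int\!\!\int_0^\infty\sum_j|1(D^2>E)\psi_j(x)|^2\,dE\,dx\ge\int\!\!\int_0^{2V(x)}\Big(\frac{\rho(x)}2-e(\sqrt E,x)\Big)dE\,dx .$$
Thus $M_1(D^2-V;\mathbb R^3)\le\int\!\int_0^{2V(x)}e(\sqrt E,x)\,dE\,dx$, and (i) gives the case $\gamma=1$. For $\gamma>1$, apply this case to $(V-E)_+$ and integrate against $\gamma(\gamma-1)E^{\gamma-2}dE$.

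**Lemma 6.** *Let $\kappa>0$ and $U\ge0$. Suppose that $\mathbb B(x,1/\kappa)$ is good whenever $U(x)>0$. Then*
$$N(D^2+\kappa^2-U;\mathbb R^3)\le C\int\big(U^{3/2}+\kappa^{-1}|B|U\big).$$

*Proof.* We may assume $U\in L^{3/2}$. Let $T=D^2+\kappa^2$. Let $\psi_1,\dots,\psi_J$ span a negative subspace, with the $T^{1/2}\psi_j$ orthonormal. Then $J\le\int U\rho<\infty$, where $\rho=\sum|\psi_j|^2$. Where $U(x)>0$, Bessel's inequality and (i) give
$$\sum_j|1(T\le E)\psi_j(x)|^2\le\sum_{k\ge0,\ 2^k\kappa\le\sqrt E}\frac{e(2^{k+1}\kappa,x)}{4^k\kappa^2}\le C\Big(\sqrt E+\frac{|B(x)|}\kappa\Big).$$
Argue as in (ii), with $T$ in place of $D^2$, and integrate over $0<E<4U(x)$. This gives
$$J\ge2\int U\rho-C\int\big(U^{3/2}+\kappa^{-1}|B|U\big).$$
Since $\int U\rho\ge J$, the lemma follows. $\square$

**Part (iii).** Let $\ell(x)$ be the largest $r\le L(x)$ with $\int_{\mathbb B(x,r)}V^{3/2}\le1$. Then $\ell$ is positive and $1$-Lipschitz, and
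$$\ell^{-1}\le L^{-1}+C\mathcal V^{1/2}.\tag{7}$$
Choose a maximal disjoint family of balls $\mathbb B(x_j,\ell(x_j)/100)$. Put $r_j=\ell(x_j)/10$ and $\mathbb B_j=\mathbb B(x_j,r_j)$. The balls $\mathbb B(x_j,r_j/2)$ cover $\mathbb R^3$, the $\mathbb B_j$ have bounded overlap, and $9r_j\le\ell\le11r_j$ on $\mathbb B_j$. Hence there are $\chi_j\in C_c^\infty(\mathbb B_j)$, $j\ge1$, with $\sum\chi_j^2=1$ and $|\nabla\chi_j|\le C/r_j$.

Only balls meeting $\Omega$ matter, and these lie in $\Omega^*$. All sums of eigenvalue bounds below run over such balls. Put $\phi_j=r_j^2\sup_{\mathbb B_j}|B|$, and note that $\phi_j\le r_j^2B^*(x)$ for $x\in\mathbb B_j$.

*The case $\gamma=0$.* Call $\mathbb B_j$ active if it meets $\Omega$ and $\phi_j\ge1$. Apply IMS with the active $\chi_j$ and with $\chi_0=(\sum_{\text{inactive}}\chi_j^2)^{1/2}$. The error $I$ is at most $C\ell^{-2}$, and it vanishes outside the active balls.

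On an active ball, use Lemma 6 with $\kappa=1/r_j$ and $U=(V+I+r_j^{-2})1_{\mathbb B_j}$. Here $\int U^{3/2}\le C$, and hence $\int U\le Cr_j$. So the ball contributes at most $C(1+\phi_j)\le 2C\phi_j$.

For the $\chi_0$ term, use $D^2\ge(-i\nabla-A)^2-|B|$ and (3). This term contributes at most
$$C\int_\Omega V^{3/2}+C\,\#\{\text{active balls}\}+C\sum_{\text{inactive}}\phi_j^{3/2}.$$
The total is therefore at most $C\int_\Omega V^{3/2}+C\sum_j\phi_j$. Since $\sum_j\phi_j\le C\int_{\Omega^*}B^*/\ell$, the claim follows from (7).

*The case $0<\gamma<1$.* We keep only a fraction of the kinetic energy, as in [LLS]. Let
$$v(x)=\min\Big\{\ell(x)^{-2},\ \sup_{R\ge\ell(x)}\Big(\frac1{|\mathbb B(x,R)|}\int_{\mathbb B(x,R)}V^{3/2}\Big)^{2/3}\Big\},\qquad v_j=v(x_j).$$
Then $v\le\mathcal V$, $v_jr_j^2\le1$ and $\int_{\mathbb B_j}V^{3/2}\le Cr_j^3v_j^{3/2}$. Moreover $v$ is comparable to $v_j$ on $\mathbb B_j$. Indeed, for $x,y\in\mathbb B_j$ and $R\ge\ell(x)$ we have $\mathbb B(x,R)\subset\mathbb B(y,2R)$ and $2R\ge\ell(y)$.

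For $E>0$ put $E_j=E+v_j$ and $\theta_j=\min\{1,\delta E_jr_j^2\}$. Then
$$\|Du\|^2\ge\sum_j\theta_j\|\chi_jDu\|^2\ge\frac12\sum_j\theta_j\|D(\chi_ju)\|^2-\int\sum_k\theta_k|\nabla\chi_k|^2|u|^2 .$$
Fix an absolute constant $\delta\le\frac12$ so small that $\sum_k\theta_k|\nabla\chi_k|^2\le E_j/2$ on each $\mathbb B_j$. With $U_j=2(V+v_j)1_{\mathbb B_j}$, we get
$$D^2+E-V\ge\frac12\sum_j\chi_j\Big(\theta_jD^2+\frac{E_j}2-U_j1_{\{U_j>E_j/2\}}\Big)\chi_j .$$
Let $J_j=\int_{\{U_j>E_j/2\}}U_j^{3/2}$, so that $J_j\le Cr_j^3v_j^{3/2}$. Apply Lemma 6 with $\kappa^2=E_j/(2\theta_j)\ge r_j^{-2}$. The $j$th term contributes at most
$$C\Big(\theta_j^{-3/2}+\frac{\phi_j}{r_j^2\theta_j^{1/2}E_j}\Big)J_j\le CJ_j+C(1+\phi_j)\frac{v_j}{E+v_j}.$$
Here we used $\theta_j^{-3/2}\le1+C(E_jr_j^2)^{-3/2}$ and $\theta_j\ge\delta v_jr_j^2$. Integration against $\gamma E^{\gamma-1}dE$ gives
$$M_\gamma\le C\sum_j\Big(\int U_j^q+(1+\phi_j)v_j^\gamma\Big)\le C\int_{\Omega^*}\Big(\mathcal V^q+(\ell^{-3}+B^*/\ell)\mathcal V^\gamma\Big).$$
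Now use (7). $\square$

## 4. Control of the error terms

In Sections 4–6 we prove Theorem 1. Put
$$\lambda=1/\hbar,\qquad t=\mu/\hbar,\qquad\mathcal N=\lambda^3+t\lambda=\hbar^{-3}(1+\mu\hbar).$$
Then $P_W=\lambda^{-2}D_{tA}^2+W$. Condition (2) reads $t^{1-\alpha}\le K\lambda^{2+\alpha}$, and so
$$t^{3/(2+\alpha)}\le C\mathcal N,\qquad 1+t=o(\mathcal N).\tag{8}$$
It suffices to prove $\Delta\to0$ along a sequence satisfying (2), with $\hbar\to0$ and $\mu\hbar\to\beta\in[0,\infty]$. We fix such a sequence, and unlabelled limits refer to it.

Case (a) reduces to bounded $\Omega$. Indeed, suppose $W\ge c$ for $|x|>R$. Put $\Omega'=\Omega\cap\mathbb B(0,R+1)$ and $W'=W-c1_{\{|x|>R\}}$, so that $W'_-=W_-$. Domain monotonicity and IMS give, for small $\hbar$,
$$M_\gamma(P_W;\Omega')\le M_\gamma(P_W;\Omega)\le M_\gamma(P_{W'};\Omega').$$

Let $L_t(x)$ be the largest $r\le\langle x\rangle/2$ such that $\mathbb B(x,r)$ is good for the field $tB$. It is positive and $1$-Lipschitz. Put
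$$B_t^*(x)=\sup_{\mathbb B(x,L_t(x))}t|B|,\qquad g_t=B_t^*/L_t+L_t^{-3}.$$

Suppose that $r_0\le\langle x\rangle/2$ and that $\operatorname{osc}_{\mathbb B(x,r)}B\le hr^\alpha$ for all $r\le r_0$. Then
$$L_t(x)\ge r_0\qquad\text{or}\qquad g_t(x)\le10(th)^{3/(2+\alpha)}.\tag{9}$$
Indeed, if $L=L_t(x)<r_0$, then by maximality and continuity equality holds in the definition of a good ball. Hence $L^{-2}\le thL^\alpha$ and $B_t^*(x)\le9thL^\alpha$. Therefore $g_t(x)\le10thL^{\alpha-1}\le10(th)^{3/(2+\alpha)}$.

**Lemma 7.** *The functions $g_t/\mathcal N$ are locally uniformly bounded and tend to $0$ almost everywhere.*

*Proof.* Near a point where $B\neq0$, balls of some fixed radius are good for all $t$. There $g_t\le C(1+t)=o(\mathcal N)$. Near a point of $Z$, (8) and (9) give $g_t\le C\mathcal N$.

Almost every $x\in Z$ is a density point of $Z$. For such $x$, every point of $\mathbb B(x,r)$ lies within $o(r)$ of $Z$, so $\operatorname{osc}_{\mathbb B(x,r)}B=o(r^\alpha)$. For $\alpha=0$ this is just continuity. Thus (9) applies with arbitrarily small $h$, and $g_t(x)=o(\mathcal N)$. $\square$

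Let $\Phi(s)=s^q+s^\gamma$ in case (c), and $\Phi(s)=s^q$ otherwise. Write $[U]=\int_\Omega\Phi(|U|)$.

**Lemma 8.** *We have*
$$\lim_{\varepsilon\to0}\ \limsup\ \sup_{U\ge0,\ [U]\le\varepsilon}\ \mathcal N^{-1}M_\gamma(P_{-U};\Omega)=0 .$$

*Proof.* Extend $U$ by zero. We apply Theorem 3 to the field $tB$, with $L=L_t$ and $V=\lambda^2U$. Let $\mathcal U^{3/2}$ be the maximal function of $U^{3/2}$.

*Cases (a) and (b).* Let $p=2q/3$. Let $G_t=g_t$ if $\gamma>0$, and $G_t=B_t^*/L_t$ if $\gamma=0$. We claim that
$$\|G_t\|_{L^p(\Omega^*)}=o(\mathcal N),\qquad B_t^*\le Ct\langle x\rangle^{-\nu}\ \text{ on }\Omega^*,\quad\text{for some }\nu>3/q.\tag{10}$$
For bounded $\Omega$, the sets $\Omega^*$ lie in a fixed ball, and (10) follows from Lemma 7.

In case (b) the bound on $B_t^*$ is immediate. For large $|x|$, (8) and (9) with $r_0=\langle x\rangle/2$ give
$$G_t/\mathcal N\le C\big(\langle x\rangle^{-3(\nu+\alpha)/(2+\alpha)}+\langle x\rangle^{-\nu-1}+1_{\{\gamma>0\}}\langle x\rangle^{-3}\big).$$
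The right side is in $L^p$, because $q\nu>3$ and $q\ge\frac32$, with $p>1$ when $\gamma>0$. Lemma 7 and dominated convergence now give (10).

For $\gamma>0$, Theorem 3, Hölder's inequality and the maximal theorem give
$$M_\gamma(P_{-U};\Omega)\le C\Big(\lambda^3\|U\|_q^q+t\lambda\|U\|_q^{q-1}+\|G_t\|_{L^p(\Omega^*)}\|U\|_q^\gamma\Big).$$
This also holds for $\gamma=0$. In that case the weak type $(1,1)$ bound gives $\int_F\mathcal U^{1/2}\le C|F|^{2/3}\|U\|_{3/2}^{1/2}$ for measurable $F$. Summing over dyadic shells and using $\nu>2$, we get $\int\langle x\rangle^{-\nu}\mathcal U^{1/2}\le C\|U\|_{3/2}^{1/2}$. The lemma follows in these two cases.

*Case (c).* By (9) with $r_0=\frac12$, we have $g_t\le C\mathcal N$ everywhere. Theorem 3(ii) gives $M_\gamma(P_{-U};\Omega)\le C\mathcal N[U]$.

*Case (d).* Make an IMS cut in $R<|x|<R+1$. By (3), the outer part contributes at most
$$C\lambda^3\int_{\Omega\cap\{|x|>R\}}(U+K|B|+\hbar^2I)^q .$$
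The inner part is covered by case (a). Let $\hbar\to0$, then $\varepsilon\to0$, and then $R\to\infty$. $\square$

## 5. Spectral flow and the local Weyl law

Let $b,l>0$ with $m:=bl^2/(2\pi)\in\mathbb N$, and let $A^0=\frac b2\mathbf e_3\times x$. Spinors on the torus of side $l$ are those satisfying
$$\psi(x+l\mathbf e_j)=e^{iA^0(l\mathbf e_j)\cdot x}\psi(x),\qquad j=1,2,3 .$$
Lemma 4 holds for them, with the same proof.

**Lemma 9.** *Let $0<\delta\le\frac1{20}$. Let $\mathbf a$ be a continuous $l\mathbb Z^3$-periodic vector field with continuous curl, and suppose $|\operatorname{curl}\mathbf a|\le\delta b$. Let $\mathsf n(\Lambda)$ be the number of eigenvalues of $D_{A^0+\mathbf a}$ on the torus in $(-\Lambda,\Lambda)$. If $\Lambda>0$ and $\Lambda+2\pi/l\le\sqrt{\delta b}$, then*
$$m\Big(\frac{\Lambda l}\pi-1\Big)\le\mathsf n(\Lambda)\le m\Big(\frac{\Lambda l}{\pi(1-3\delta)}+1\Big).$$

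*Proof.* Consider $D(\theta,s)=D_{A^0+s\mathbf a}+\theta\sigma_3$ for $(\theta,s)\in\mathbb R\times[0,1]$. These are norm-continuous bounded perturbations of a self-adjoint operator with compact resolvent, whose spectrum is unbounded in both directions.

Locally in $(\theta,s)$, the eigenvalues have a continuous nondecreasing enumeration $(\xi_j)_{j\in\mathbb Z}$, counted with multiplicity. It is unique up to a shift of the index. The parameter set is simply connected, so there is a global such enumeration.

Multiplication by $e^{2\pi ix_3/l}$ intertwines $D(\theta+2\pi/l,s)$ and $D(\theta,s)$. Hence
$$\xi_j(\theta+2\pi/l,s)=\xi_{j+k}(\theta,s)$$
for an integer $k$ that is independent of $j,\theta,s$.

We compute $k$ at $s=0$. There the operator is the direct sum of the operators $D_\perp+p\sigma_3$, with $p\in\theta+(2\pi/l)\mathbb Z$. The two-dimensional Landau–Dirac operator $D_\perp$ anticommutes with $\sigma_3$. Its kernel is the lowest Landau level, which has dimension $m$ and on which $\sigma_3=1$. On the orthogonal complement, $D_\perp^2\ge2b$. So the spectrum of $D(\theta,0)$ in $(-\sqrt{2b},\sqrt{2b})$ consists of the numbers $p$ in that interval, each with multiplicity $m$. Exactly $m$ eigenvalues cross zero in one period, all upwards. Thus $k=m$.

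Now take $s=1$. By analytic perturbation theory [Ka, Ch. VII], $\xi_j$ is piecewise analytic in $\theta$, and $\xi_j'=\langle\psi,\sigma_3\psi\rangle$ for a normalised eigenvector $\psi$. So $|\xi_j'|\le1$, and Lemma 4 gives $\xi_j'\ge1-2\delta-\xi_j^2/b$. Integrating over $0\le\theta\le2\pi/l$, we obtain at $\theta=0$
$$\xi_{j+m}-\xi_j\le\frac{2\pi}l\quad\text{for all }j,\qquad\xi_{j+m}-\xi_j\ge(1-3\delta)\frac{2\pi}l\quad\text{if }|\xi_j|\le\Lambda .$$
Counting separately in each residue class of $j$ modulo $m$ proves the lemma. $\square$

Define $w_\gamma(b,E)=\lim p_\gamma(\mu\hbar b,E)/(1+\mu\hbar)$. By (1),
$$w_0(b,E)=\frac{p_0(\beta b,E)}{1+\beta}\quad(\beta<\infty),\qquad w_0(b,E)=\frac{b\sqrt E}{2\pi^2}\quad(\beta=\infty).$$
The function $w_\gamma$ is obtained from $w_0$ in the same way as $p_\gamma$ from $p_0$. It is continuous and at most $C(E^q+bE^{q-1})$.

For each $x_0$, fix an orientation of the axes with one axis parallel to $B(x_0)$; any orientation will do if $B(x_0)=0$. Let $Q_a=Q_a(x_0)$ be the open cube with this orientation, centre $x_0$ and side $a$. Let $\overline M(Q,E)$ and $\underline M(Q,E)$ be the upper and lower limits of $\mathcal N^{-1}M_\gamma(P_{-E};Q)$.

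**Proposition 10.** *For every $x_0$ and every $E>0$, both $a^{-3}\overline M(Q_a,E)$ and $a^{-3}\underline M(Q_a,E)$ tend to $w_\gamma(|B(x_0)|,E)$ as $a\to0$.*

*Proof.* It suffices to treat $\gamma=0$. The other cases follow by integration in the energy, using Fatou's lemma and monotonicity in $E$ for domination. Take $x_0=0$ and $B(0)=b_0\mathbf e_3$ with $b_0\ge0$. Put $\omega(a)=\sup_{Q_{2a}}|B-B(0)|$.

*Case 1: $\beta<\infty$.* Dilate by $\lambda$. Then $P_0$ becomes $D^2$, with field $\mu\hbar B(\hbar\,\cdot)$. On $Q_{2a\lambda}$ this field differs from the constant $\beta B(0)$ by at most $\varepsilon=\mu\hbar\,\omega(a)+|\mu\hbar-\beta|b_0$.

Let $D^0$ be the operator with this constant field. On any cube of side $s$ in $Q_{2a\lambda}$, the Poincaré gauges at its centre give $\|(D-D^0)u\|\le s\varepsilon\|u\|$. Fix $s>4$. For small $a$, and far along the sequence, we may therefore replace $D$ by $D^0$ on such cubes at the cost of changing $E$ by $1/s$.

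For a lower bound, pack $Q_{a\lambda}$ with disjoint cubes of side $s$. For an upper bound, cover it with cubes of side $s$ centred on $(s-\sqrt s)\mathbb Z^3$, and use IMS with error $C/s$. As $a\to0$, all limit points of the two quantities in the proposition lie between
$$\frac{N((D^0)^2-E+1/s;C_s)}{(1+\beta)s^3}\qquad\text{and}\qquad\frac{N((D^0)^2-E-C/s;C_s)}{(1+\beta)(s-\sqrt s)^3}.$$
Let $s\to\infty$, and use (4) and the continuity of $p_0$.

*Case 2: $\beta=\infty$ and $b_0=0$.* By Theorem 3(ii),
$$N(P_{-E};Q_a)\le E^{-1}M_1(P_{-2E};Q_a)\le C_E\int_{Q_a}(\lambda^3+t\lambda|B|+g_t).$$
Here $\lambda^3=o(\mathcal N)$, so Lemma 7 gives $\overline M(Q_a,E)\le C_E\,\omega(a)a^3$.

*Case 3: $\beta=\infty$ and $b_0>0$.* Put $b=tb_0$. Then $\lambda^2=o(b)$ and $\mathcal N\sim t\lambda$. In the Poincaré gauge, $tA=A^0+tA^1$, where $|A^1|\le a\,\omega(a)$ and $|\operatorname{curl}A^1|\le\omega(a)$ on $Q_{2a}$.

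Fix $0<\delta\le\frac1{20}$. Let $l$ be the least number $\ge(1+\delta)a$ with $bl^2\in2\pi\mathbb N$, so that $l\to(1+\delta)a$. Choose a cutoff $\chi\in C_c^\infty(Q_{(1+\delta)a})$ with $\chi=1$ on $Q_a$ and $|\nabla\chi|\le C/(\delta a)$. Extend $\mathbf a=t\chi A^1$ periodically. For small $a$,
$$|\operatorname{curl}\mathbf a|\le Ct\,\omega(a)/\delta\le\delta b,$$
so Lemma 9 applies.

The torus operator agrees with $D_{tA}$ on $Q_a$. Hence $N(P_{-E};Q_a)\le\mathsf n(\lambda\sqrt E)$, and
$$a^{-3}\overline M(Q_a,E)\le\frac{(1+\delta)^3}{1-3\delta}\cdot\frac{b_0\sqrt E}{2\pi^2}.$$

For the lower bound, let $\Lambda=(1-\sqrt\delta)\lambda\sqrt E$. Let $\mathcal E$ be the spectral subspace of the torus operator for $(-\Lambda,\Lambda)$. All balls of radius $l/2$ are good for the torus field. As in Theorem 3(i), Lemma 5 shows that the density of $\mathcal E$ is eventually at most $Cb\Lambda$.

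Choose $\zeta\in C_c^\infty(Q_a)$ with $0\le\zeta\le1$ and $\zeta=1$ on $Q_{(1-\delta)a}$. The compression of $1-\zeta^2$ to $\mathcal E$ has trace at most $C\delta a^3b\Lambda$. So at most $C\sqrt\delta\,a^3b\Lambda$ of its eigenvalues exceed $\sqrt\delta$. For $\psi\neq0$ in the span of its remaining eigenvectors, $\|\zeta\psi\|^2\ge(1-\sqrt\delta)\|\psi\|^2$. Hence, for large $\lambda$,
$$\|D_{tA}(\zeta\psi)\|^2\le(\Lambda+\|\nabla\zeta\|_\infty)^2\|\psi\|^2<\lambda^2E\|\zeta\psi\|^2 .$$
These spinors $\zeta\psi$ lie in $H_0^1(Q_a)$, so $N(P_{-E};Q_a)\ge\mathsf n(\Lambda)-C\sqrt\delta\,a^3b\Lambda$. Lemma 9 gives
$$a^{-3}\underline M(Q_a,E)\ge(1-C\sqrt\delta)\frac{b_0\sqrt E}{2\pi^2}.$$
Let $a\to0$ and then $\delta\to0$. $\square$

## 6. Proof of Theorem 1

In all four cases $W_-^q+|B|W_-^{q-1}\in L^1(\Omega)$. By (1) and dominated convergence, the function
$$\mathcal W(c)=\int_\Omega w_\gamma(|B|,cW_-)\,dx$$
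is continuous, and $(1+\mu\hbar)^{-1}\int_\Omega p_\gamma(\mu\hbar|B|,W_-)\to\mathcal W(1)$. It remains to show that $\mathcal N^{-1}M_\gamma(P_W;\Omega)\to\mathcal W(1)$.

Fix $\eta\in(0,1)$ and $\varepsilon>0$. Put $c_-=1-\eta$ and $c_+=1/(1-\eta)$. Let $x\in\Omega$ be an $L^q$-Lebesgue point of $W$ with $E:=-W(x)>0$. By Proposition 10 and the continuity and growth of $w_\gamma$, all sufficiently small cubes $Q=Q_a(x)$ satisfy $\overline Q\subset\Omega$ and
$$\int_Q\Phi(|W+E|)\le\varepsilon\int_QW_-^q,$$
$$\overline M(Q,c_+E)\le\int_Q\big(w_\gamma(|B|,c_+W_-)+\varepsilon W_-^q\big),$$
$$\underline M(Q,c_-E)\ge\int_Q\big(w_\gamma(|B|,c_-W_-)-\varepsilon W_-^q\big).$$
By Vitali's covering theorem, finitely many disjoint such cubes $Q^k$, with energies $E_k$, have a union $G$ with $[W_-1_{\Omega\setminus G}]\le\varepsilon$. The function $V_0=\sum_kE_k1_{Q^k}$ then satisfies
$$[W_--V_0]+[(W+V_0)1_G]\le C\varepsilon .$$

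*Lower bound.* Let $U=\eta^{-1}|W+V_0|1_G$, so that $[U]\le C\eta^{-q}\varepsilon$. On $G$ we have $P_{-c_-V_0}\ge(1-\eta)P_W+\eta P_{-U}$. By (5) and domain monotonicity,
$$\sum_kM_\gamma(P_{-c_-E_k};Q^k)\le M_\gamma(P_W;\Omega)+M_\gamma(P_{-U};\Omega).$$
Divide by $\mathcal N$, pass to the limit, and then let $\varepsilon\to0$. Lemma 8 gives
$$\liminf\mathcal N^{-1}M_\gamma(P_W;\Omega)\ge\mathcal W(c_-).$$

*Upper bound.* Restrict $V_0$ to slightly smaller concentric cubes, obtaining $V_1$ with $[W_--V_1]\le C\varepsilon$. Choose a smooth partition $\chi_0^2+\sum_{k\ge1}\chi_k^2=1$ with $\chi_k\in C_c^\infty(Q^k)$ and $\chi_0V_1=0$. Its IMS error $I$ is bounded and compactly supported. Since $P_0\ge0$, IMS gives
$$M_\gamma(P_{-c_+V_1}+\hbar^2I;\Omega)\le\sum_kM_\gamma(P_{-c_+E_k};Q^k).$$
Also,
$$P_W\ge(1-\eta)(P_{-c_+V_1}+\hbar^2I)+\eta P_{-U},\qquad U=\eta^{-1}\big(|W_--V_1|+\hbar^2I\big),$$
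and $[U]\le C\eta^{-q}\varepsilon$ for small $\hbar$. By (5) and Lemma 8, letting $\varepsilon\to0$ gives
$$\limsup\mathcal N^{-1}M_\gamma(P_W;\Omega)\le\mathcal W(c_+).$$
Finally let $\eta\to0$. $\square$

## 7. Proof of Theorem 2

### A zero mode with Gaussian decay

We follow the method of Loss and Yau [LY]. Put
$$X=(x_1x_3-x_2,\ x_2x_3+x_1,\ 1-x_1^2-x_2^2).$$
Then $\operatorname{div}X=2x_3$ and $x\cdot X=x_3$. Hence $e^{-|x|^2}X$ is divergence-free.

With $\varrho=x_1^2+x_2^2$, we have $|X|^2=\varrho(1+x_3^2)+(1-\varrho)^2\ge\frac34$. If $X_3<0$, then $X_1^2+X_2^2>1$. It follows that $|X|+X_3\ge1/(2|X|)$ everywhere. Thus
$$\psi_*=\frac{e^{-|x|^2/2}}{\sqrt{2(|X|+X_3)}}\begin{pmatrix}|X|+X_3\\X_1+iX_2\end{pmatrix}$$
is smooth and nowhere zero. Its spin density is $\psi_*^\dagger\sigma\psi_*=e^{-|x|^2}X$.

The vectors $\sigma_1\psi_*,\sigma_2\psi_*,\sigma_3\psi_*,i\psi_*$ form an orthogonal basis of $\mathbb C^2\cong\mathbb R^4$. The identity $\operatorname{div}(\psi_*^\dagger\sigma\psi_*)=0$ says that $-i\sigma\cdot\nabla\psi_*$ is orthogonal to $i\psi_*$. Therefore $D_{A_*}\psi_*=0$, where
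$$A_{*,j}=|\psi_*|^{-2}\operatorname{Re}\big[(\sigma_j\psi_*)^\dagger(-i\sigma\cdot\nabla\psi_*)\big].$$
The Gaussian factors cancel in this formula. So $A_*$ and its derivatives up to order two are $O(\langle x\rangle^d)$, for some absolute constant $d\ge1$.

Let $\zeta\in C_c^\infty(\mathbb B(0,1))$ equal $1$ on $\mathbb B(0,\frac12)$. For large $R$, put $A_R=\zeta(x/R)A_*$ and $\psi_R=\zeta(2x/R)\psi_*$. Both are supported in $\mathbb B(0,R)$, and
$$\|A_R\|_{C^2}\le CR^d,\qquad\|D_{A_R}\psi_R\|\le Ce^{-cR^2}\|\psi_R\|.\tag{11}$$

### Packing

Set $c_0=3(3d+7)$. We suppress the index $n$ where possible. With $\lambda=1/\hbar$ and $t=\mu/\hbar$, define
$$\tau=t^{1/(2+\alpha)},\qquad S=\tau^{1-\alpha}/\lambda=K_n^{1/(2+\alpha)},\qquad R=S^{1/(3d+7)},\qquad\ell=R^d/\tau .$$
Then $R\to\infty$ and, for large $n$, $\tau\ge S\lambda$. Hence $\ell R^2\to0$ and $t\ge\lambda^2$.

Pass to a subsequence with $\sum_n1/R_n<1$. Choose disjoint cubes $\Gamma_n\subset(0,1)^3$ of side $1/R_n$. In $\Gamma_n$ place disjoint balls $\mathbb B(y,\ell R)$, at least
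$$c(\ell R^2)^{-3}=c\,\tau^3R^{-3d-6}=c\,Rt\lambda$$
in number. Put
$$A^{(n)}(x)=\frac1{t\ell}\sum_yA_R\Big(\frac{x-y}\ell\Big).$$
By (11), $\|\operatorname{curl}A^{(n)}\|_\infty\le CR^d/(t\ell^2)$ and $\|\nabla\operatorname{curl}A^{(n)}\|_\infty\le CR^d/(t\ell^3)$. Since $\ell\le1$, interpolation gives
$$\|A^{(n)}\|_\infty+\|\operatorname{curl}A^{(n)}\|_{C^{0,\alpha}}\le\frac{CR^d}{t\ell^{2+\alpha}}=CR^{-d(1+\alpha)}\le\frac CR .$$
So $A=\sum_nA^{(n)}$ is continuous, and its curl is continuous, $\alpha$-Hölder and compactly supported. On $\Gamma_n$ we have $A=A^{(n)}$.

The spinors $u_y=\psi_R((\cdot-y)/\ell)$ have disjoint supports in $\Gamma_n$. By (11),
$$\|D_{tA}u_y\|\le C\tau e^{-cR^2}\|u_y\| .$$
We claim that $\tau e^{-cR^2}=o(\lambda)$. If $\alpha=0$, this holds because $\tau/\lambda=R^{3d+7}$. If $\alpha>0$, the hypothesis on $K_n$ gives $R\ge\log\lambda$. Then $\tau^{1-\alpha}=S\lambda\le R^{3d+7}e^R$, which again proves the claim.

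Thus, for large $n$, the form $P_{-2}+1$ is negative on the span of the $u_y$. Since $t\lambda\ge\mathcal N/2$, we obtain
$$M_\gamma(P_{-2};\Omega)\ge cRt\lambda\ge\tfrac c2R\,\mathcal N .$$
By (1), the Weyl term $\hbar^{-3}\int_\Omega p_\gamma(\mu\hbar|B|,2)$ is $O(\mathcal N)$. Hence $\Delta\to\infty$ along the subsequence. $\square$
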